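\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Domains with real analytic boundary]{Boundary extension and symmetries of domains with real analytic boundary in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every proper holomorphic mapping between bounded domains with real analytic boundary in $\C^n$ extends holomorphically across the boundary. No pseudoconvexity and no a priori regularity are assumed. The new step is H\"older continuity, which holds for proper mappings from any bounded Lipschitz domain onto any bounded domain of finite type. We then show that a bounded domain with real analytic boundary has noncompact automorphism group if and only if it is biholomorphic to a polynomial ellipsoid.
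\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims. The first is to prove that proper holomorphic mappings between bounded domains with real analytic boundary in $\C^n$ extend holomorphically to a neighborhood of the closure. The second is to determine all such domains with noncompact automorphism group.

Both questions belong to the program of H.~Poincar\'e \cite{Po}, in which domains are studied through the local invariants of their boundaries. The local part of this program is well developed. Levi nondegenerate hypersurfaces were treated by S.~S.~Chern and J.~Moser \cite{CM}. M.~Kol\'a\v r \cite{Kol} classified the stability groups of Levi degenerate hypersurfaces of finite type in $\C^2$, and found that nonlinear symmetries occur only on the models $\im w=|z|^k$. To apply such results to domains, one has to know that mappings between domains extend to the boundary.

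For strongly pseudoconvex domains with real analytic boundary, biholomorphisms extend holomorphically by C.~Fefferman's theorem \cite{Fe} and the reflection principle of H.~Lewy and S.~Pinchuk. Proper mappings between weakly pseudoconvex domains were treated by M.~S.~Baouendi and L.~P.~Rothschild \cite{BR} and by K.~Diederich and J.~E.~Forn\ae ss \cite{DF3}. Without pseudoconvexity, extension was proved by Diederich and Pinchuk for $n=2$ \cite{DP1}, and by R.~Shafikov for targets with algebraic boundary \cite{Sh2}. In arbitrary dimension, Diederich and Pinchuk proved it for mappings which are continuous up to the boundary \cite{DP2}, or whose graph extends as an analytic set \cite{DP3}. The general case $n\ge3$ has, to our knowledge, remained open, even for automorphisms (see \cite{TJ} for a recent account). Theorem \ref{ext} below settles it.

The missing step was continuity. The classical proofs of H\"older continuity (see \cite{DF2}) use a bounded plurisubharmonic exhaustion function of the source and a lower bound for the Kobayashi metric of the target. Neither is available without pseudoconvexity. We use instead a plurisubharmonic function which is controlled by the distance to the boundary of the \emph{envelope of holomorphy}. Where this distance is small, the mapping sends discs close to the boundary of the target, and finite type forces their images to be small. Where it is large, the mapping extends to a large ball. The three circles theorem connects the two estimates.

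As for symmetries, B.~Wong and J.-P.~Rosay proved that the ball is the only strongly pseudoconvex domain with noncompact automorphism group (see the survey \cite{IK}). E.~Bedford and S.~Pinchuk obtained polynomial ellipsoids in the pseudoconvex finite type case of Levi corank at most one \cite{BP1}, in the convex finite type case \cite{BP2}, and for all real analytic boundaries in $\C^2$ \cite{BP3}. They conjectured the same answer in all dimensions. A.~Zimmer \cite{Zi} studied pseudoconvex domains of finite type in which an orbit accumulates at two or more points. Theorem \ref{class} gives the classification for arbitrary real analytic boundaries. For $n\ge3$ it includes domains which are not pseudoconvex.

Section 2 fixes notation and states the results we quote. Section 3 proves the extension theorem. In Section 4 we characterize the higher dimensional analogs of the models $\im w=|z|^k$ by a property of their nonlinear symmetry. In Section 5 we combine the two results to classify domains with noncompact automorphism group.

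\section{Notation and preliminaries}

Throughout, $n\ge2$ and $\Delta$ is the unit disc. A bounded domain $D$ has smooth (real analytic) boundary if $D=\{\rho<0\}$, where $\rho$ is smooth (real analytic near $\partial D$) and $d\rho\neq0$ on $\{\rho=0\}$. We write $\delta_D(x)$ for the distance from $x$ to $\partial D$. The letter $C$ denotes constants, and $a\approx b$ means $C^{-1}b\le a\le Cb$.

The \emph{type} of $M=\{\rho=0\}$ at $p$ is the supremum of $\ord\rho(p+\gamma)/\ord\gamma$ over all nonconstant holomorphic germs $\gamma:(\C,0)\to(\C^n,0)$. A compact real analytic hypersurface contains no complex curves \cite{DF1}, and hence has finite type at every point \cite{DA}. We need the following inequality from \cite{DA}, for an ideal $I$ in the maximal ideal $\mathfrak m$ of the ring $\mathcal O$ of holomorphic germs at $0\in\C^n$:
\begin{equation}\label{dangelo}
\dim\mathcal O/I\le\Big(\sup_\gamma\,\inf_{g\in I}\frac{\ord (g\circ\gamma)}{\ord\gamma}\Big)^n .
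\end{equation}

If $M$ is real analytic near $q$, we complexify $\rho$ and put
$$\cM=\{(x,y):\rho(x,\bar y)=0\},\qquad S_y=\{x:\rho(x,\bar y)=0\}.$$
Then $\cM$ is a complex manifold in the variables $(x,\bar y)$, and $x\in S_y$ if and only if $y\in S_x$. As usual, the Segre varieties $S_y$ are taken in a fixed small polydisc around $q$, with $y$ in a smaller one, so that they are connected. If $M$ contains no complex curves, the Segre map $y\mapsto S_y$ is finite-to-one near $q$ (see \cite{DF3,BER}).

We will use the following theorem of Diederich and Pinchuk.

\begin{theorem}[\cite{DP2}]\label{DP}
Let $f:D\to D'$ be a proper holomorphic mapping between bounded domains with real analytic boundary in $\C^n$. If $f$ extends continuously to $\overline D$, then it extends holomorphically to a neighborhood of $\overline D$.
\end{theorem}

The envelope of holomorphy of a bounded domain $D$ is a Stein Riemann domain $\widehat D\supset D$ over $\C^n$. For $x\in D$, let $r(x)$ be the radius of the largest schlicht Euclidean ball in $\widehat D$ centered at $x$. The following properties are classical (see \cite[\S5.4]{Ho}).
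\begin{enumerate}
\item[(R1)] $r$ is bounded, and $r\ge\delta_D$.
\item[(R2)] $|r(x)-r(x')|\le|x-x'|$ whenever the segment $[x,x']$ lies in $D$.
\item[(R3)] $-\log r$ is plurisubharmonic on $D$.
\item[(R4)] The germ at $x$ of a bounded holomorphic function on $D$ extends to the ball $B(x,r(x))$ with the same bound.
\end{enumerate}

By theorems of H.~Cartan (see \cite{Na}), the automorphism group of a bounded domain $\Omega$ is a Lie group. Its Lie algebra $\g$ consists of the holomorphic vector fields on $\Omega$ which are complete in real time. A sequence which diverges in $\Aut(\Omega)$, i.e.\ leaves every compact set, has a subsequence converging locally uniformly to a mapping into $\partial\Omega$. If $\partial\Omega$ is real analytic, this limit is constant.

Finally, write $(z,w)\in\C^{n-1}\times\C$. A real polynomial $P(z)$ is \emph{balanced} if there are positive integers $m_1,\dots,m_{n-1}$ such that every monomial $z^\alpha\bar z^\beta$ of $P$ satisfies $\sum\alpha_j/m_j=\sum\beta_j/m_j=1$. If moreover $P(z)>0$ for $z\ne0$, we call
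$$E_P=\{|w|^2+P(z)<1\}$$
a \emph{polynomial ellipsoid}. It is bounded and has real analytic boundary. It need not be pseudoconvex, as $P=|z_1|^4+|z_2|^4-\frac32|z_1z_2|^2$ shows. The mapping
$$(Z,\tau)\mapsto\Big(Z_j\Big(\frac2{\tau+i}\Big)^{1/m_j},\ \frac{\tau-i}{\tau+i}\Big)$$
takes $\Omega_P=\{\im\tau>P(Z)\}$ biholomorphically onto $E_P$. The real translations in $\tau$ show that $\Aut(E_P)$ is noncompact.

\section{Extension of proper mappings}

In this section we prove the following two results.

\begin{theorem}\label{holder}
Let $D,D'\subset\C^n$ be bounded domains. Assume that $\partial D$ is Lipschitz, and that $\partial D'$ is smooth and of finite type at every point. Then there is $\gamma>0$ such that every proper holomorphic mapping $f:D\to D'$ is H\"older continuous on $\overline D$ with exponent $\gamma$.
\end{theorem}

\begin{theorem}\label{ext}
Every proper holomorphic mapping $f:D\to D'$ between bounded domains with real analytic boundary in $\C^n$ extends holomorphically to a neighborhood of $\overline D$.
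\end{theorem}

Since a compact real analytic hypersurface has finite type, Theorem \ref{ext} follows from Theorems \ref{holder} and \ref{DP}. So we only have to prove Theorem \ref{holder}.

Write $\delta=\delta_D$. As $\partial D$ is Lipschitz, we can cover $\overline D$ by finitely many open balls $B_k$, and find vectors $\nu_k$ with $|\nu_k|\le1$ and constants $0<c<1$, $\eps_0>0$, such that
\begin{equation}\label{cone}
x+s\nu_k\in D,\quad \delta(x+s\nu_k)\ge cs\qquad(x\in D\cap2B_k,\ 0\le s\le\eps_0).
\end{equation}
Here $2B_k$ is the concentric ball of twice the radius. For balls away from the boundary we take $\nu_k=0$.

\begin{proposition}\label{psh}
There are $\eta>0$ and a continuous plurisubharmonic function $u$ on $D$ with $-Cr^\eta\le u<0$.
\end{proposition}

For pseudoconvex $D$ we have $r=\delta$, and this is due to P.~Harrington \cite{Ha}. The proof below uses the patching of translates of N.~Kerzman and J.-P.~Rosay \cite{KR} and J.-P.~Demailly \cite{De}, and an iteration as in B.-Y.~Chen \cite{Ch}. The point is that these arguments need no regularity of $\widehat D$. The regularity of $D$ suffices.

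\begin{proof}
Let $0<\eps\le\eps_0$ and $x\in D\cap2B_k$. By (R1), (R2) and \eqref{cone},
$$r(x)+\eps\ \ge\ r(x+\eps\nu_k)\ \ge\ \max\{c\eps,\,r(x)-\eps\}\ \ge\ \tfrac c4\,(r(x)+\eps).$$
By (R3), the function $v_k(x)=-\log r(x+\eps\nu_k)$ is plurisubharmonic on $D\cap2B_k$. It satisfies
$$0\le v_k+\log(r+\eps)\le A,\qquad A=\log(4/c).$$
Choose $\chi_k\in C_0^\infty(2B_k)$ with $0\le\chi_k\le A+1$ and $\chi_k=A+1$ on $B_k$. Choose $K$ so that every $\chi_k+K|x|^2$ is plurisubharmonic, and put
$$v(x)=K|x|^2+\max_{k:\,x\in2B_k}\big(v_k(x)+\chi_k(x)\big).$$
Near $\partial(2B_k)$ the $k$-th term is at most $A-\log(r+\eps)$, while some other term is at least $A+1-\log(r+\eps)$. Hence $v$ is continuous and plurisubharmonic on $D$. Moreover, $v+\log(r+\eps)$ is bounded independently of $\eps$. Adding a constant to $v$, we get a continuous plurisubharmonic function $w_\eps$ with
$$\log\frac\eps{r+\eps}-C_0\ \le\ w_\eps\ \le\ \log\frac\eps{r+\eps}\ <0,$$
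where $C_0$ does not depend on $\eps$. Put $b=C_0+\log2$ and $L=e^{2b}$. Then
\begin{equation}\label{levels}
w_\eps\ge-b\ \text{ on }\{r\le\eps\},\qquad w_\eps<-2b\ \text{ on }\{r\ge L\eps\}.
\end{equation}

Let $\eps_j=L^{-j}\eps_0$. Define $u_0=-1$ and, for $j\ge1$,
$$u_j=\begin{cases}\max\{u_{j-1},\ 2^{-j}w_{\eps_j}/b\}&\text{on }\{r<\eps_{j-1}\},\\ u_{j-1}&\text{on }\{r\ge\eps_{j-1}\}.\end{cases}$$
By \eqref{levels}, $u_j\ge-2^{-j}$ on $\{r\le\eps_j\}$ for all $j\ge0$. On $\{r=\eps_{j-1}\}$ we therefore have
$$2^{-j}w_{\eps_j}/b<-2^{1-j}\le u_{j-1}.$$
By induction, each $u_j$ is continuous, negative and plurisubharmonic. The sequence is increasing and locally stationary. Its limit $u$ has the required properties, with $\eta=\log2/\log L$.
\end{proof}

The next statement replaces the estimate for the Kobayashi metric. The first half of its proof is J.~D'Angelo's argument for the openness of finite type \cite{DA}.

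\begin{proposition}\label{disc}
Let $M$ be the boundary of a smooth bounded domain, of finite type at every point, and let $B\subset\C^n$ be a ball. There are $C,\theta>0$ such that every holomorphic mapping $\phi:\Delta\to B$ whose image lies within distance $\eps$ of $M$ satisfies $|\phi'(0)|\le C\eps^\theta$.
\end{proposition}

\begin{proof}
By the Cauchy estimates and compactness, we may assume that $\eps$ is small and that $\phi(0)$ is close to a given point $p\in M$. Let $T$ be an integer not smaller than the type at $p$, and put $k=T^n$, $m=2k$. Let $\mathcal Q$ be the space of real polynomials on $\C^n$ of degree at most $m$ which vanish at $0$. Denote by $Q_x\in\mathcal Q$ the Taylor polynomial of $\rho(x+\cdot)-\rho(x)$.

We claim that there is a closed ball $\mathcal B\subset\mathcal Q$ centered at $Q_p$ with the following property. If $Q\in\mathcal B$, and $\psi$ is a holomorphic germ with $\psi(0)=0$ and $Q\circ\psi=O(|t|^{m+1})$, then $\psi'(0)=0$.

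Every $Q\in\mathcal Q$ can be written as
$$Q=2\re q_0+\sum_{0<|\alpha|\le m}\re\big(x^\alpha\overline{b_\alpha}\big)=2\re q_0+|q_1|^2-|q_2|^2,$$
where $q_1=\frac12(x^\alpha+b_\alpha)_\alpha$ and $q_2=\frac12(x^\alpha-b_\alpha)_\alpha$. Here $q_0$ and $b_\alpha$ are holomorphic polynomials which vanish at $0$ and depend continuously on $Q$. For a unitary matrix $U$, let $I(Q,U)$ be the ideal generated by $q_0$ and the components of $q_1-Uq_2$.

Suppose that $Q\circ\psi=O(|t|^{m+1})$ and $\psi'(0)\neq0$. Then $q_0\circ\psi=O(t^{m+1})$. The coefficients of $t^a\bar t^{\,b}$, $1\le a,b\le k$, show that the first $k$ Taylor coefficients of $q_1\circ\psi$ and of $q_2\circ\psi$ have the same Gram matrix. Hence $(q_1-Uq_2)\circ\psi=O(t^{k+1})$ for some unitary $U$. Since $\psi$ is an immersion, it follows that
$$\dim\mathcal O/(I(Q,U)+\mathfrak m^{k+1})\ge k+1 .$$
This is a closed condition on $(Q,U)$. If the claim were false, compactness of the unitary group would give $U$ with $\dim\mathcal O/I(Q_p,U)>T^n$. By \eqref{dangelo}, there would be a curve $\gamma$ along which this ideal, and hence $Q_p$, vanishes to order greater than $T\ord\gamma$. As $m\ge T$, the same would hold for $\rho(p+\cdot)$. This contradicts the choice of $T$, and the claim is proved.

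Let $J(Q,\psi)$ denote the $m$-jet of $Q\circ\psi$ at $0$. It is a polynomial function of $Q$ and of the first $m$ Taylor coefficients of $\psi$. Let $Q$ range over $\mathcal B$, and these coefficients over a fixed closed ball. By the claim, $J$ vanishes only where $\psi'(0)=0$. The \L ojasiewicz inequality gives
$$|\psi'(0)|\le C|J(Q,\psi)|^{\theta_0}$$
for some $\theta_0>0$.

We apply this to $Q=Q_{\phi(0)}$ and $\psi=\phi-\phi(0)$. Then $J(Q,\psi)$ is the nonconstant part of the Taylor polynomial of degree $m$ of $\rho\circ\phi$. We have $|\rho\circ\phi|\le C\eps$, and the derivatives of $\rho\circ\phi$ of order $m+1$ are uniformly bounded for $|t|\le\frac12$. So this Taylor polynomial is $O(\eps)$ for $|t|\le\eps^{1/(m+1)}$, and its coefficients are $O(\eps^{1/(m+1)})$. The proposition follows with $\theta=\theta_0/(m+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
Let $u$ be given by Proposition \ref{psh}. The mapping $f$ is a finite branched covering, so
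$$u'(x')=\max\{u(x):f(x)=x'\}$$
is a negative continuous plurisubharmonic function on $D'$. By the Hopf lemma, $\delta_{D'}\le C|u'|$. Since $u(x)\le u'(f(x))<0$, we obtain
\begin{equation}\label{dist}
\delta_{D'}(f(x))\le Cr(x)^\eta\qquad(x\in D).
\end{equation}
On the ball $B(x,\delta(x))$ we have $r\le2r(x)$, by (R1) and (R2). Apply Proposition \ref{disc} to the discs $t\mapsto f(x+t\delta(x)e)$, $|e|=1$. By \eqref{dist} this gives
\begin{equation}\label{first}
\delta(x)\,|df(x)|\le Cr(x)^{\alpha}\qquad(x\in D),
\end{equation}
where $0<\alpha<1$ depends only on $D$ and $D'$.

We now replace $\delta$ by $r$ on the left hand side. Fix $\kappa\in(0,\frac14]$ with $\kappa\sup r\le\eps_0$. Let $x\in D\cap B_k$, and put
$$r_0=r(x),\qquad s=\kappa r_0,\qquad x_1=x+s\nu_k .$$
By \eqref{cone} and (R2), on $B(x_1,cs/2)$ we have $\delta\ge cs/2$ and $r\le2r_0$. So \eqref{first} gives
$$r_0|df|\le Cr_0^\alpha\quad\text{on }B(x_1,cs/2).$$
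By (R4), the germ of $f$ at $x$ has an extension $\tilde f$ to $B(x,r_0)$, bounded independently of $x$. It agrees with $f$ on $B(x_1,cs/2)$, because the union of this ball and the segment $[x,x_1]$ is a connected subset of $D\cap B(x,r_0)$. By the Cauchy estimates,
$$r_0|d\tilde f|\le C\quad\text{on }B(x_1,r_0/2).$$
The three radii $cs/2<s<r_0/2$ have fixed ratios, and $|x-x_1|\le s$. Hadamard's three circles theorem, applied on the complex lines through $x_1$, gives
$$r_0|df(x)|\le Cr_0^{\gamma},\qquad\gamma=\alpha\,\frac{\log(2\kappa)}{\log(c\kappa)}\in(0,1).$$
Since $r\ge\delta$, we conclude that
$$|df(x)|\le Cr(x)^{\gamma-1}\le C\delta(x)^{\gamma-1}\qquad(x\in D).$$
By the Hardy--Littlewood lemma for Lipschitz domains, $f$ is H\"older continuous on $\overline D$ with exponent $\gamma$.
\end{proof}

In particular, a biholomorphism between bounded domains with real analytic boundary extends to a biholomorphism between neighborhoods of their closures. Thus the local invariants of the boundary are invariants of the domain.

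\section{Symmetries with time function of finite rank}

Let $M=\{\rho=0\}$ be a real analytic hypersurface. Let $V$ be a holomorphic vector field whose real part is tangent to $M$. We write $V_x$ for its action in $x$, and $\bar V_y$ for the action of its conjugate in $\bar y$. Put
$$h=V_x\rho=-\bar V_y\rho\quad\text{on }\cM,\qquad\cM^*=\{(x,y)\in\cM:h\neq0\}.$$
Near each point of $\cM^*$ there is a unique function $R(x,\bar y)$, holomorphic in $(x,\bar y)$, such that
\begin{equation}\label{time}
R=0\ \text{ on }\cM,\qquad V_xR=i/2 .
\end{equation}
Up to the factor $i/2$, it is the complex time in which the flow of $V$ travels from $S_y$ to $x$. We call $R$ the \emph{time function} of $V$. The function $(V_x+\bar V_y)R$ vanishes on $\cM$ and is annihilated by $V_x$, so it is zero. Hence $\bar V_yR=-i/2$, and by uniqueness $R(x,\bar y)=\overline{R(y,\bar x)}$.

We say that $R$ has \emph{rank at most $N$} if locally it is a sum of $N$ products $F_a(x)\overline{G_a(y)}$ with $F_a,G_a$ holomorphic. Equivalently, all minors of order $N+1$ of the matrix $(\partial_x^\alpha\partial_{\bar y}^\beta R)_{\alpha,\beta}$ vanish identically. This property is preserved by analytic continuation and by locally uniform limits.

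\begin{proposition}\label{local}
Assume that $M$ contains no complex curves, and that $V$ vanishes at $q\in M$. Assume that there are points $\zeta\in M$ arbitrarily close to $q$ such that $(\zeta,\zeta)\in\cM^*$ and $R$ has finite rank near $(\zeta,\zeta)$. Then there are holomorphic coordinates $(z,w)$ centered at $q$ in which
$$M=\{\im w=P(z)\},\qquad V=w\Big(w\frac\partial{\partial w}+\sum_j\frac{z_j}{m_j}\frac\partial{\partial z_j}\Big),$$
and $R(x,\bar x)=(P(z)-\im w)/|w|^2$. Here $P$ is balanced with respect to $m_1,\dots,m_{n-1}$, and $P(z)\ne0$ for $z\neq0$.
\end{proposition}

For $n=2$ and $P=|z|^k$, the field $V$ generates the nonlinear symmetries described in \cite{Kol}. The first step of the proof is a continuation along Segre varieties, in the manner of S.~Webster \cite{We} and R.~Shafikov \cite{Sh1}.

\begin{proof}
We work in a neighborhood of $q$, which we shrink when needed. Since $\cM^*$ is connected, $R$ has finite rank near all of its points. Let $Z(V)$ be the zero set of $V$.

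If $h(x,\cdot)\equiv0$ on $S_x$, then $V$ is tangent to $S_x$. So all points of the local orbit of $x$ have the same Segre variety, and $V(x)=0$ because the Segre map is finite-to-one. Thus for $x\notin Z(V)$ the set $\{y\in S_x:h(x,\bar y)\neq0\}$ is nonempty and connected.

\emph{Step 1: $R$ is meromorphic at $(q,q)$.}
Near $(x,y)\in\cM^*$, write $R=\sum F_a\overline{G_a}$ with the least possible number of terms. The span of the germs $F_a$ is locally constant in $(x,y)$. By the previous paragraph it depends only on $x$, and we denote it by $\cL_x$. The spaces $\cL_x$ form a local system outside $Z(V)$. By Hermitian symmetry, the $G_a$ are a basis of $\cL_y$. The identity $V_xR=i/2$ shows that $\cL$ contains the constants, and that $VF$ is constant for every $F\in\cL$.

Let $x_0\in Z(V)$, and suppose that some $y_0\in S_{x_0}$ is not in $Z(V)$. Fix a basis $G_a$ of $\cL$ near $y_0$. For $(x,y)\in\cM^*$ near $(x_0,y_0)$, the corresponding values $F_a(x)$ solve the linear system
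$$\sum_aF_a(x)\,\overline{G_a}=0\ \text{ on }S_x\text{ near }y_0,\qquad\sum_aF_a(x)\,\overline{VG_a}=-i/2 .$$
The solution is unique. Indeed, the difference of two solutions gives a first integral of $V$ in $\cL$ which vanishes on $S_x$. It vanishes identically, since $V$ is transversal to $S_x$ at $y$. After we parametrize $S_x$ near $y_0$, the coefficients of the system are holomorphic in $x$ near $x_0$. By Cramer's rule, the $F_a$ are meromorphic near $x_0$.

Only finitely many points $x_0$ satisfy $S_{x_0}\subset Z(V)$, because the Segre map is finite-to-one. So $\cL$ extends to a local system of spaces of meromorphic germs on a ball around $q$ with finitely many points removed. This set is simply connected. By Levi's extension theorem, $\cL$ has a basis of functions which are meromorphic on the whole ball.

Choose this basis as $F_0=\tau$, $F_1=1$, $F_2,\dots,F_N$, with $V\tau=1$ and $VF_a=0$ for $a\geq1$. By \eqref{time} and Hermitian symmetry,
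$$R=\sum_{a,b\ge1}c_{ab}F_a(x)\overline{F_b(y)}-\frac{\tau(x)-\overline{\tau(y)}}{2i},$$
where $(c_{ab})$ is Hermitian. Write $F_a=f_a/d$, where $d=f_1$ and the holomorphic germs $f_0,\dots,f_N$ have no common factor. Since $V(q)=0$ and $V\tau=1$, we have $d(q)=0$. The function
\begin{equation}\label{Rtilde}
\widetilde R=d(x)\overline{d(y)}R=\sum_{a,b\ge1}c_{ab}f_a(x)\overline{f_b(y)}-\frac{f_0(x)\overline{d(y)}-d(x)\overline{f_0(y)}}{2i}
\end{equation}
is holomorphic in $(x,\bar y)$ and vanishes on $\cM$. The representation of $R$ is minimal, so $\widetilde R(x,\cdot)\not\equiv0$ whenever $f(x)=(f_0(x),\dots,f_N(x))\neq0$.

\emph{Step 2: $V$ is divisible by $d$.}
With $\mu=Vd/d$, we have
\begin{equation}\label{Vf}
Vf_0=\mu f_0+d,\qquad Vf_a=\mu f_a\quad(a\ge1).
\end{equation}
Near a generic point of $\{d=0\}$ we have $f\neq0$, and $d=t^k$ for some coordinate $t$. Write $V=t^lY$, where $Y$ does not vanish at that point, and suppose that $l<k$. By \eqref{Vf}, $\beta=\mu/t^l$ is holomorphic. The equation $Yd=\beta d$ shows that $Y$ is tangent to $\{t=0\}$, and on this hypersurface $Yf=\beta f$. So the direction of $f$ is constant along an orbit of $Y$ in $\{t=0\}$.

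For all $x$ in this orbit, $S_x$ lies in one and the same hypersurface $\{\widetilde R(x,\cdot)=0\}$. Hence $S_x$ is constant along the orbit, a contradiction. Therefore $l\ge k$, and $V=d\,Y$ with $Y$ holomorphic near $q$. Now \eqref{Vf} becomes
\begin{equation}\label{Yf}
Yf_0=\beta f_0+1,\qquad Yf_a=\beta f_a\quad(a\ge1).
\end{equation}
Here $\beta$ is holomorphic, because the $f_a$ have no common factor.

\emph{Step 3: $\widetilde R$ is a defining function of $M$.}
The function $h$ is divisible on $\cM$ by both $d(x)$ and $\overline{d(y)}$. These two germs are relatively prime on $\cM$. Otherwise $\cM$ would contain a product of two hypersurfaces, and the Segre map would be constant on one of them. So $h=d(x)\overline{d(y)}\,h_1$ with $h_1$ holomorphic.

Write $\widetilde R=m\rho$. Applying $V_x$ and restricting to $\cM$, we get $mh=\frac i2\,d(x)\overline{d(y)}$. Hence $mh_1=i/2$, and $m$ is a unit. In particular $d\widetilde R\neq0$ at $q$, so $f(q)\neq0$.

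\emph{Step 4: the coordinates.}
We may divide all the $f_a$ by a common unit, changing $Y$ and $\beta$ accordingly. Suppose that $f_a(q)\neq0$ for some $a\ge1$, and normalize $f_a=1$. Then \eqref{Yf} gives $\beta=0$ and $Yf_0=1$. The orbit of $Y$ through $q$ is then a nonconstant curve on which $d=0$ and $f_1,\dots,f_N$ are constant. By \eqref{Rtilde} it lies in $M$, which is impossible.

So $f_1,\dots,f_N$ vanish at $q$, and we normalize $f_0=1$. Then $\beta=-1$. Put $w=-d=-1/\tau$ and $E=-Y$. We obtain
$$V=wE,\qquad Ef_a=f_a\quad(a\ge1),\qquad\widetilde R(x,\bar x)=\sum_{a,b\ge1}c_{ab}f_a\overline{f_b}-\im w .$$
By Step 3, $dw\neq0$ at $q$. The common zero set of $f_1=-w,f_2,\dots,f_N$ lies in $M$, so it is $\{q\}$. Thus $E(q)=0$, and $(f_1,\dots,f_N)$ is a finite mapping germ.

The flow of $E$ at time $2\pi i$ preserves this mapping, so it has finite order. Hence $iE$ generates a local circle action fixing $q$, which can be linearized by averaging. We can take the eigenfunction $w$ as one of the linearizing coordinates, and then $E=w\partial_w+\sum a_jz_j\partial_{z_j}$. Each $f_a$, $a\geq1$, is a sum of monomials of weight one with respect to $E$. By finiteness, some $f_a$ contains a pure power $z_j^{m_j}$, so $a_j=1/m_j$. It follows that
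$$\widetilde R(x,\bar x)=P(z)+2\re\big(\bar w\,\ell(z)\big)+c_0|w|^2-\im w,$$
where $P$ is balanced, $\ell$ is a holomorphic polynomial of weight one, and $c_0$ is real.

Finally, make the change of coordinates
$$w'=\frac w{1+2i\ell(z)+ic_0w},\qquad z_j'=z_j\,(w'/w)^{1/m_j}.$$
Then $R(x,\bar x)=(P(z')-\im w')/|w'|^2$. Moreover $V(-1/w')=1$, and the functions $z_j'^{\,m_j}/w'$ are first integrals of $V$. So $M$ and $V$ have the stated form. If $P(z)=0$ for some $z\neq0$, then $M$ contains the curve $\sigma\mapsto(\sigma^{K/m_j}z_j,0)$, where $K=\prod m_j$. This is again impossible.
\end{proof}

\section{Classification of domains with noncompact automorphism group}

\begin{theorem}\label{class}
A bounded domain $\Omega\subset\C^n$ with real analytic boundary has noncompact automorphism group if and only if it is biholomorphic to a polynomial ellipsoid.
\end{theorem}

One implication was noted in Section 2. From now on we assume that $\Aut(\Omega)$ is noncompact, and write $M=\partial\Omega=\{\rho=0\}$. As in \cite{BP1}, we construct a parabolic vector field by scaling, and then study it at a zero. We denote by $\varphi^X_\sigma$ the local flow of a holomorphic vector field $X$ in complex time $\sigma$.

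\begin{proposition}\label{fields}
Every $X\in\g$ extends holomorphically to a neighborhood of $\overline\Omega$.
\end{proposition}

\begin{proof}
Write $\varphi_t=\varphi_t^X$, and let $\Omega_k$ be the $1/k$-neighborhood of $\Omega$. Consider the set of real $t$ for which $\varphi_t$ extends holomorphically to $\Omega_k$ with $|\varphi_t|\le k$. By Montel's theorem it is closed, and by Theorem \ref{ext} these sets cover $\mathbb R$. So one of them contains an interval $[a,a']$. By Vitali's theorem, the extensions depend continuously on $t\in[a,a']$.

The matrix $d\varphi_a$ is invertible on $\overline\Omega$, since $\varphi_{-a}$ also extends. On $\Omega$ we have
$$\varphi_b-\varphi_a=\Big(\int_a^bd\varphi_t\,dt\Big)X .$$
For $b>a$ close to $a$, the matrix on the right is invertible near $\overline\Omega$. This extends $X$.
\end{proof}

Suppose that $g_j\in\Aut(\Omega)$ converge to a constant $p\in M$. Choose affine coordinates $(z,w)$ centered at $p$ in which $\rho=-\im w+O(|z|^2+|w|^2)$, and put
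$$W_j=(dg_j)^{-1}\frac\partial{\partial w}.$$

\begin{proposition}\label{limit}
Let $\lambda_j>0$ tend to $0$, and assume that the fields $V_j=\lambda_jW_j$ are uniformly bounded on some ball $B\Subset\Omega$. Then a subsequence of $V_j$ converges locally uniformly on $\Omega$ to an element of $\g$. In particular, $\g\neq0$.
\end{proposition}

\begin{proof}
Let $H$ be the upper half plane and $e=(0,1)\in\C^{n-1}\times\C$. The flow of $V_j$ is
$$\Phi^j_\sigma(x)=g_j^{-1}\big(g_j(x)+\lambda_j\sigma e\big).$$
The tangent hyperplane to $M$ at $p$ is $\{\im w=0\}$, so $\Phi^j$ is defined on any given compact subset of $H\times\Omega$ when $j$ is large. After passing to a subsequence, $\Phi^j$ converges to a holomorphic mapping $\Phi:H\times\Omega\to\overline\Omega$, and $V_j$ converges on $B$.

For small $\sigma$ and $x$ in a smaller ball, $\Phi_\sigma(x)$ is the flow of $\lim V_j$. So $\det d_x\Phi\not\equiv0$, and by Hurwitz's theorem it vanishes nowhere. Hence each $\Phi_\sigma$ is open, and maps $\Omega$ into $\Omega$. Also $V_j=(d_x\Phi^j)^{-1}\partial_\sigma\Phi^j$ converges locally uniformly on $\Omega$ to a field $V$.

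For small $\sigma\in H$, $\Phi_\sigma$ is the local flow of $V$. So every $x\in\Omega$ equals $\Phi_{is}(x')$ for some $x'\in\Omega$ and $s>0$. Then $t\mapsto\Phi_{t+is}(x')$ is an integral curve of $V$ through $x$, defined for all real $t$. Thus $V\in\g$.

For the last assertion take $\lambda_j=1/\max_{\overline B}|W_j|$. This tends to $0$ because $dg_j\to0$, and the limit field is not zero.
\end{proof}

\begin{proposition}\label{uniform}
\emph{(a)} There are a divergent sequence $g_j$ in $\Aut(\Omega)$ and a nonzero $X\in\g$ such that the fields $X_j=(g_j)_*X$ are bounded in $\g$.

\emph{(b)} Let $g_j$ and $X$ be as in \emph{(a)}, and let $\zeta\in M$ satisfy $X\rho(\zeta)\neq0$. Then the $g_j$ extend to injective, uniformly bounded holomorphic mappings on a fixed neighborhood of $\zeta$.
\end{proposition}

\begin{proof}
(a) If the identity component $\Aut_0$ of $\Aut(\Omega)$ is noncompact, it contains a closed subgroup $\{\varphi^X_t\}$ isomorphic to $\mathbb R$. We take $g_j=\varphi_j^X$, so that $X_j=X$.

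Suppose that $\Aut_0$ is compact, and let $g_j\to p\in M$ be any divergent sequence. For $k\in\Aut_0$ we have $kg_j=g_jk_j$ with $k_j\in\Aut_0$, and hence $k(p)=p$. So every $X\in\g$ vanishes at $p$.

If $X\ne0$, then $dX(p)$ is not nilpotent. Otherwise some jet of $\varphi^X_t$ at $p$ would be a nonconstant polynomial in $t$. But $\Aut_0$ is the exponential of a bounded subset of $\g$, so the jets of its elements at $p$ are bounded. Therefore the spectral radius of $dX(p)$ is at least a constant multiple of $\|X\|$.

Now fix any nonzero $X\in\g$. The eigenvalues of $dX_j(p)$ are those of $dX$ at the point $g_j^{-1}(p)\in M$. They are bounded, and hence so is $X_j$.

(b) The real part of $X$ is tangent to $M$, and that of $iX$ is transversal at $\zeta$. So there are an arbitrarily small imaginary $\sigma$ and a neighborhood $U$ of $\zeta$ such that $\varphi^X_\sigma(U)\subset\Omega$, and such that $\rho$ decreases along the paths $\varphi^X_{s\sigma}(x)$, $0\le s\le1$, for $x\in U$. By Proposition \ref{fields}, the $X_j$ are uniformly bounded on a fixed neighborhood of $\overline\Omega$. Hence, if $\sigma$ is small, all $\varphi_{-\sigma}^{X_j}$ are defined on $\Omega$ and uniformly bounded. The mappings $\varphi^{X_j}_{-\sigma}\circ g_j\circ\varphi^X_\sigma$ are the required extensions to $U$.
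\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Take $g_j$ and $X$ as in Proposition \ref{uniform}. Levi nondegenerate points are dense in $M$, since each component of $M$ is compact and real analytic. If $X\rho$ vanished on an open set of such points, then $X$ would lie in the kernel of the Levi form there, and so $X=0$. Hence we can choose a Levi nondegenerate point $\zeta$ with $X\rho(\zeta)\neq0$. After passing to a subsequence, $g_j$ converges to a constant $p\in M$, on $\Omega$ and on a neighborhood $U$ of $\zeta$. We shrink $U$ when needed, and define $W_j$ on $\Omega\cup U$ as above.

\emph{Step 1: a Harnack inequality.}
On $U\times U$ we have
$$\rho\big(g_j(x),\overline{g_j(y)}\big)=a_j(x,\bar y)\,\rho(x,\bar y),$$
where $a_j$ is holomorphic in $(x,\bar y)$ and Hermitian symmetric. Apply $W_j$ in the variable $x$ and restrict to $\cM$. This gives
\begin{equation}\label{aj}
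a_j(x,\bar y)\,\big\langle\partial_x\rho(x,\bar y),W_j(x)\big\rangle=\rho_w\big(g_j(x),\overline{g_j(y)}\big)\longrightarrow i/2
\end{equation}
uniformly. In particular, for large $j$ the vector $W_j(x)$ is not annihilated by any of the covectors $\partial_x\rho(x,\bar y)$, $y\in S_x\cap U$.

By Levi nondegeneracy, for $x$ near $\zeta$ the directions of these covectors fill a fixed neighborhood of the direction of $\partial\rho(\zeta)$. A linear form without zeros on an open cone has modulus comparable to its norm on the unit vectors of any smaller closed cone. Hence, for $(x,y)\in\cM$ near $(\zeta,\zeta)$,
\begin{equation}\label{harnack}
\big|\big\langle\partial_x\rho(x,\bar y),W_j(x)\big\rangle\big|\approx|W_j(x)|,
\end{equation}
uniformly in $j$. By \eqref{aj}, $|W_j(x)|\approx|a_j(x,\bar y)|^{-1}$, and by symmetry $|W_j(x)|\approx|W_j(y)|$.

Fix $\xi\in S_\zeta$ close to $\zeta$, with $\xi\ne\zeta$. Then $S_\xi$ and $S_\zeta$ meet transversally at $\zeta$. So for all $x$ close to $\zeta$ there is a point $y\in S_x\cap S_\xi$ near $\zeta$, and
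$$|W_j(x)|\approx|W_j(y)|\approx|W_j(\xi)|\approx|W_j(\zeta)| .$$

Put $\lambda_j=1/|W_j(\zeta)|$, which tends to $0$, and $V_j=\lambda_jW_j$. By Proposition \ref{limit}, a subsequence of $V_j$ converges, on $\Omega$ and near $\zeta$, to a field $V\in\g$. By \eqref{harnack}, $V\rho(\zeta)\neq0$.

\emph{Step 2: the time function of $V$ has finite rank.}
The functions
$$R_j(x,\bar y)=\lambda_j^{-1}\rho\big(g_j(x),\overline{g_j(y)}\big)$$
vanish on $\cM$, and $(V_j)_xR_j\to i/2$ uniformly. Integrating along the flow of $V_j$, we see that $R_j$ converges near $(\zeta,\zeta)$ to the time function $R$ of $V$. In particular, $R(x,\bar x)<0$ for $x\in\Omega$ near $\zeta$.

It also follows that $|\rho\circ g_j|\le C\lambda_j$ on a ball around $\zeta$. By Proposition \ref{disc}, $|g_j-g_j(\zeta)|\le C\lambda_j^\theta$ on a smaller ball. Fix $m$ with $\theta(m+1)>1$. In the definition of $R_j$, replace $\rho$ by its Taylor polynomial of degree $m$ at $g_j(\zeta)$. This changes $R_j$ by $o(1)$. The resulting function has rank at most the dimension of the space of holomorphic polynomials of degree at most $m$. Hence $R$ has finite rank near $(\zeta,\zeta)$.

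\emph{Step 3: the flow diverges.}
Write $\varphi_t=\varphi_t^V$. The functions $\tau_j=R_j(\cdot,\bar\zeta)$ are uniformly bounded on $U$. They are holomorphic on any given relatively compact subset of $\Omega$ when $j$ is large, and $V_j\tau_j\to i/2$ there.

Suppose that $x\in U\cap\Omega$ and $\varphi_t(x)\in U$. Integrating along the orbits of $V_j$ and letting $j\to\infty$, we get $|t|\le C$. So the flow is not recurrent, and $\{\varphi_t\}$ is not relatively compact in $\Aut(\Omega)$. Hence there are $t_k\to+\infty$ such that $\varphi_{t_k}$ converges to a constant $q\in M$.

Thus $V$ has no zeros in $\Omega$. Also $V(q)=0$, because $V\circ\varphi_{t_k}=d\varphi_{t_k}V\to0$. By Proposition \ref{uniform}(b), applied to $\varphi_{t_k}$ and $V$, and by Vitali's theorem, $\varphi_{t_k}(\zeta)\to q$. The mappings $\varphi_{t_k}$ preserve $M$ and $V$, so the time function has finite rank at the points $\varphi_{t_k}(\zeta)$.

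We can therefore apply Proposition \ref{local} at $q$. In the coordinates it provides, $\Omega$ is given near $q$ by $\im w>P(z)$, since $R$ is negative on the side of $\Omega$. If $P$ took a negative value, then $\Omega$ would contain points with $w=0$, and these are zeros of $V$. Hence $P(z)>0$ for $z\neq0$.

\emph{Step 4: the biholomorphism.}
For small $s>0$, the set $O=\{\im w>P(z),\ |w|<s\}$ lies in the coordinate patch, and contains all points of $\Omega$ near $q$. The mapping
$$\Psi(z,w)=(Z,\tau)=\big(z_jw^{-1/m_j},\,-1/w\big)$$
takes $O$ biholomorphically onto $\Omega_P\cap\{|\tau|>1/s\}$, and takes $V$ to $\partial/\partial\tau$. So an orbit which meets $O$ at a point with $\re\tau\ge0$ stays in $O$ at all later times. An orbit which meets $O$ at a point with $\re\tau\le0$ was in $O$ at all earlier times.

Let $x\in\Omega$. Then $\varphi_{t_k}(x)\in O$ for large $k$. Since $\re\tau$ grows at unit speed along orbits in $O$, we cannot have $\re\tau\le0$ at all these points. Hence $\varphi_t(x)\in O$ for all large $t$, and
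$$\Xi(x)=\Psi(\varphi_t(x))-(0,t)$$
does not depend on $t$ for $t$ large. This defines an injective holomorphic mapping $\Xi:\Omega\to\Omega_P$. It is onto, since $(Z,\tau)\in\Omega_P$ is the image of $\varphi_{-t}(\Psi^{-1}(Z,\tau+t))$ for large $t$. Therefore $\Omega$ is biholomorphic to $\Omega_P$, and hence to $E_P$.
\end{proof}

\end{document}
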